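\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Stability of two-dimensional Fermi gases\\ with attractive zero-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider several species of fermions in $\R^2$, with attractive point interactions between different species. We prove stability of the second kind for all masses, scattering lengths and particle numbers. The lower bound is linear in the number of particles outside the largest species. In particular, the energy of the two-dimensional Fermi polaron is bounded below uniformly in the number of fermions, for every mass ratio. The proof rests on a sharp estimate for a dilation invariant quotient of kinetic and interaction energies. This estimate also gives the exact exponential rate at which the binding energy blows up, when the number of species tends to infinity and when the impurity becomes light. The two rates are determined by the best Lieb--Thirring and Gagliardo--Nirenberg constants, respectively.
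\end{abstract}

\section{Introduction}

The subject of this paper is the Hamiltonian of $N$ particles in the plane which acts as
\begin{equation}\label{H0}
H_0=-\sum_{i=1}^N\frac1{2m_i}\Delta_{x_i},\qquad X=(x_1,\dots,x_N)\in\R^{2N},
\end{equation}
away from collisions, and whose wave functions obey the contact condition
\begin{equation}\label{BP}
\psi=\xi_{ij}\log\frac{a_{ij}}{|x_i-x_j|}+o(1)\quad\text{as }\ |x_i-x_j|\to0,\qquad i\sim j .
\end{equation}
The particles are divided into $q\ge2$ species of sizes $N_1,\dots,N_q$, and $\psi$ is antisymmetric within each species. We write $i\sim j$ if $i$ and $j$ belong to different species. The masses $m_i>0$ and the scattering lengths $a_{ij}=a_{ji}>0$ depend only on the species, and $\xi_{ij}$ is a function of the centre of mass of the pair and of the other positions. The interaction is always attractive. Indeed, an isolated pair has a bound state with binding energy $B=2e^{-2\gamma}(m_i^{-1}+m_j^{-1})a_{ij}^{-2}$, where $\gamma$ is Euler's constant. For $q=2$ this is the standard model of the crossover from a molecular condensate to a BCS superfluid in planar atomic gases, and the case $N_1=1$ is called the Fermi polaron; see the review \cite{LP}.

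The self-adjoint operator $H$ corresponding to (\ref{H0})--(\ref{BP}) was constructed by Dell'Antonio, Figari and Teta \cite{DFT}. Griesemer and Hofacker \cite{GH} obtained it, for general masses, as a limit of Schr\"odinger operators with short-range potentials. It is bounded below for each $N$. A thermodynamic description of the gas requires much more, namely \emph{stability of the second kind}, $H\ge-CN$. This is false for bosons: Frank and Seiringer \cite{FS26} recently proved that their binding energy grows exponentially in $N$, at the rate predicted by Hammer and Son \cite{HS}. For fermions, Griesemer and Linden \cite{GL} proved that the energy of the polaron is bounded below uniformly in $N$ if the impurity is more than $1.225$ times as heavy as a fermion. To our knowledge, the problem has remained open for lighter impurities, including the case of equal masses, and no bound linear in $N$ was known when two species both contain many particles. In three dimensions, stability results for $N+1$ and $2+2$ fermions are due to Moser and Seiringer \cite{MS1,MS2}. A Lieb--Thirring inequality for a different three-dimensional model, which is nonnegative by construction, was proved in \cite{FS12}.

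We shall use the following variational description of the ground state energy. Assume from now on that $N\ge3$. Let $f=\prod_{i<j,\,i\sim j}f_{ij}(|x_i-x_j|)$, where $f_{ij}$ is smooth and positive on $(0,\infty)$, depends only on the species, and equals $\log(a_{ij}/r)$ for small $r$. The set
\[
\mathcal M=\big\{\psi=f\phi:\ \phi\text{ Lipschitz with compact support, antisymmetric in each species},\ \|\psi\|_2=1\big\}
\]
does not depend on the choice of $f$. Denote by $[F]_{y,r}$ the mean of $F$ over the circle $|x-y|=r$, and by $\hat x_i$ the variables other than $x_i$. Regarding $\psi$ as a function of $x_i$, we put
\begin{equation}\label{hi}
h_i(\psi)=\lim_{r\to0}\Big\{\int_{\R^2\setminus\bigcup_{j\sim i}B(x_j,r)}|\nabla_i\psi|^2dx_i-\sum_{j\sim i}\frac{2\pi}{\log(a_{ij}/r)}\big[|\psi|^2\big]_{x_j,r}\Big\}.
\end{equation}
Lemma \ref{lemA} in the appendix shows that the ground state energy of $H$ is
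\begin{equation}\label{E}
E=\inf_{\psi\in\mathcal M}\mathcal E(\psi),\qquad\text{where }\ \mathcal E(\psi)=\sum_{i=1}^N\frac1{2m_i}\int h_i(\psi)\,d\hat x_i .
\end{equation}

Let $m_-$ and $m_+$ be the smallest and the largest mass, and set
\[
\kappa=\frac{m_+}{m_-},\qquad a=\min_{i\sim j}a_{ij},\qquad M=N-\max_\sigma N_\sigma .
\]
Let $d_i$ be the distance from $x_i$ to the second nearest of the other particles. Our main result settles the stability problem.

\begin{thm}\label{thm1}
There are absolute constants $c,C>0$ such that, for any number of species and all particle numbers, masses and scattering lengths,
\begin{equation}\label{main}
H\ \ge\ \frac{c}{q\,m_+}\sum_{i=1}^N\frac1{d_i^2}\ -\ \frac{e^{Cq\kappa}}{m_-\,a^2}\,M .
\end{equation}
\end{thm}

For two species, widely separated bound pairs give an upper bound of the same order. Hence
\[
-C(\kappa)\,B\,\min\{N_1,N_2\}\le E\le-B\,\min\{N_1,N_2\}.
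\]
Taking $N_1=1$, we see that the Fermi polaron is stable for every mass ratio.

A heuristic for the energy scale in Theorem \ref{thm1} is suggested by the work of Guo, Zeng and Zhou \cite{GZZ} on two attractive condensates in $\R^2$. They minimize the quotient of the kinetic energy by the interaction energy, imposing a separate constraint on each component. This quotient is invariant under dilations. Their energy is coercive if its infimum exceeds $1$, and collapses under dilations if the infimum is less than $1$. For fermions the constraint on each component is the Pauli principle, and the corresponding infimum is
\begin{equation}\label{O}
\mathcal O=\inf\frac{\sum_\sigma m_\sigma^{-1}\sum_n\|\nabla v_{\sigma n}\|_2^2}{\sum_{\sigma\ne\tau}m_\sigma^{-1}\int_{\R^2}\varrho_\sigma\varrho_\tau\,dx},\qquad\varrho_\sigma=\sum_n|v_{\sigma n}|^2 .
\end{equation}
Here $m_\sigma$ is the mass of species $\sigma$, and $\{v_{\sigma n}\}_n$ is orthonormal for each $\sigma$. Heuristically, when all scattering lengths equal $a$, the condition (\ref{BP}) acts at a length scale $\ell\ll a$ with the coupling constant $2\pi/\log(a/\ell)$. One therefore expects the system to contract until this constant has dropped to $\mathcal O$, which happens at the energy scale $a^{-2}e^{4\pi/\mathcal O}$. Our main step, Proposition \ref{prop1}, is a bound on a many-body version of the quotient (\ref{O}) which is uniform in $N$.

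This bound is sharp enough to confirm the exponent $4\pi/\mathcal O$ in two regimes. Recall the Lieb--Thirring inequality \cite{LT}, which states that
\begin{equation}\label{K}
K:=\inf\frac{\sum_n\|\nabla v_n\|_2^2}{\int_{\R^2}\big(\sum_n|v_n|^2\big)^2dx}>0,
\end{equation}
the infimum being over finite families in $H^1(\R^2)$ which are orthonormal in $L^2$. Its dual form is
\begin{equation}\label{LT}
\Tr(-\Delta-V)_-\le\frac1{4K}\int_{\R^2}V^2dx,\qquad t_-=\max\{-t,0\}.
\end{equation}
Recall also the sharp Gagliardo--Nirenberg inequality \cite{W},
\begin{equation}\label{GN}
\|v\|_4^4\le\frac2{a^*}\|\nabla v\|_2^2\|v\|_2^2,\qquad a^*=\|Q\|_2^2\approx11.70,
\end{equation}
where $Q\in H^1(\R^2)$ is the positive radial solution of $-\Delta Q+Q=Q^3$. For equal masses the inequality $2\varrho_\sigma\varrho_\tau\le\varrho_\sigma^2+\varrho_\tau^2$ gives $\mathcal O=K/(q-1)$, and we have the following result.

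\begin{thm}\label{thm2}
Let $m_i=\frac12$ and $a_{ij}=1$ for all $i\sim j$, and let $e(q)$ be the infimum of $E/N$ over all $N_1,\dots,N_q$. Then
\[
\lim_{q\to\infty}\frac{\log|e(q)|}{q}=\frac{4\pi}{K}.
\]
\end{thm}

Theorem \ref{thm2} is a fermionic counterpart of \cite{FS26}, in which the number of particles is unrestricted. Since $2\pi/1.456\le K\le a^*/2$ by \cite{FHJN} and (\ref{GN}), the limit lies between $2.14$ and $2.92$. For a light impurity the rate is explicit.

\begin{thm}\label{thm3}
Consider one impurity of mass $\frac12$ and $N-1$ identical fermions of mass $\frac\kappa2$, with scattering length $1$. Let $e_{\rm pol}(\kappa)$ be the infimum of $E$ over all $N$. Then
\[
\lim_{\kappa\to\infty}\frac{\log|e_{\rm pol}(\kappa)|}{\sqrt\kappa}=\sqrt{\frac{4\pi}{a^*}} .
\]
\end{thm}

The number $4\pi/a^*\approx1.074$ appears in the non-rigorous mean-field analysis of heavy-light clusters by Givois, Tononi and Petrov \cite{GTP}.

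We use three known devices. The singular interaction is replaced by a soft one in the manner of Dyson \cite{Dy} and Lieb--Yngvason \cite{LYn}. Some of the particles are frozen and serve as the source of a potential for the others, as in L\'evy-Leblond \cite{Le} and Lieb--Yau \cite{LY}. The plane is cut into squares by a stopping rule, as in \cite{LS,FS12}, although our squares depend on the configuration rather than on the one-body density. The main obstacle is that no fraction of $H_0$ can be split off from $H$, because a function with the singularity (\ref{BP}) has infinite kinetic energy. Removing the singularity in one variable destroys the antisymmetry. Lemma \ref{lem4} allows us to apply the Pauli principle nevertheless.

The remaining sections are arranged as follows. In Section 2 we estimate the many-body quotient and prove Theorem \ref{thm1}. Section 3 refines this estimate for a light impurity. In Section 4 we construct trial states, and in Section 5 we prove Theorems \ref{thm2} and \ref{thm3}. The appendix justifies (\ref{E}). Constants denoted by $c$ or $C$ are absolute, and subscripts show any further dependence.

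\section{Stability of the Second Kind}

We begin by defining the many-body quotient. For a finite set $Y\subset\R^2$ with at least two points, let $d_Y(x)$ be the second smallest of the numbers $|x-y|$, $y\in Y$. This function is positive and $1$-Lipschitz. For $y\in Y$, the number $d_Y(y)$ is the distance from $y$ to its nearest neighbour, and we put
\[
s_y=\tfrac13d_Y(y),\qquad B_y=B(y,s_y).
\]
The discs $B_y$ are disjoint, and $2s_y\le d_Y\le4s_y$ on $B_y$.

Fix $\psi\in\mathcal M$ and $0<\delta\le1$. Put $\ell=ae^{-1/\delta}$ and $\langle F\rangle=\int F|\psi|^2dX$. We ignore the null set on which two particles coincide. Given $i$ and $\hat x_i$, let $Y_i=\{x_j:j\ne i\}$, so that $d_i=d_{Y_i}(x_i)$, and let
\[
s_{ij}=\tfrac13d_{Y_i}(x_j),\qquad r_{ij}=\min\{s_{ij},\ell\}.
\]
These radii do not depend on $x_i$. Define
\[
w_i=\frac{\log(a_{ij}/|x_i-x_j|)}{\log(a_{ij}/r_{ij})}\quad\text{if }|x_i-x_j|<r_{ij}\text{ for some }j\sim i,\qquad w_i=1\quad\text{otherwise}.
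\]
Since $\log(a_{ij}/r_{ij})\ge1/\delta$, we have
\begin{equation}\label{w}
1\le w_i\le1+\delta\sum_{j\ne i}\log_+\frac{s_{ij}}{|x_i-x_j|}.
\end{equation}
The function $u_i=\psi/w_i$ is Lipschitz in $x_i$, has compact support, and satisfies $|u_i|\le|\psi|$. Set
\[
T_i=\int|\nabla_iu_i|^2dX,\qquad D_i=\int\frac{|u_i|^2}{d_i^2}dX,\qquad I_{ij}=\int\big[|u_i|^2\big]_{x_j,s_{ij}}d\hat x_i,\qquad I_i=\sum_{j\ne i}I_{ij},
\]
and let $T$, $D$, $I$ be the sums of $T_i$, $D_i$, $I_i$ over $i$. The sum defining $I_i$ includes the particles of the same species as $i$. Both $D$ and $I$ are finite, because $\psi$ has compact support and only logarithmic singularities, while $d_i^{-2}\in L^p_{\rm loc}(\R^{2N})$ for $p<2$. The identity (\ref{gs}) below then shows that $T$ is finite.

The quotient $T/I$ is unchanged when $\psi$ and the scattering lengths are dilated together. Parts (i) and (ii) of the next proposition show that it controls the energy, and part (iii) bounds it from below.

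\begin{prop}\label{prop1}
The following estimates hold.
\begin{enumerate}
\item[\rm(i)] $\displaystyle\mathcal E(\psi)\ge\sum_{i=1}^N\frac1{2m_i}\Big((1-C\delta)T_i-2\pi\delta I_i\Big)-\frac{CM}{m_-a^2}\,e^{2/\delta}$.
\item[\rm(ii)] If $\delta\le c$, then $D\le\sum_i\langle d_i^{-2}\rangle\le C(I+T)$.
\item[\rm(iii)] For every $\eps>0$ there is $C_\eps$ such that, if $q\delta^2\le1/C_\eps$, then
\[
I\le\Big(\frac{(1+\eps)q}{K}+C_\eps\Big)T .
\]
\end{enumerate}
\end{prop}

The proof needs several lemmas. The first one compares $u_i$ with $\psi$.

\begin{lem}\label{lem1}
We have $\int d_i^{-2}|\psi-u_i|^2dX\le C\delta^2(D_i+T_i)$.
\end{lem}

\noindent\textbf{Proof.} The Sobolev inequality on a disc gives
\begin{equation}\label{sob}
\|u\|_{L^4(B_y)}^2\le Cs_y\int_{B_y}\big(|\nabla u|^2+d_Y^{-2}|u|^2\big)dx .
\end{equation}
Take $Y=Y_i$. The function $\psi-u_i=(w_i-1)u_i$ vanishes outside the discs $B_y$, and $\|(w_i-1)^2\|_{L^2(B_y)}\le C\delta^2s_y$ by (\ref{w}). Apply H\"older's inequality and (\ref{sob}) on each disc, sum over $y$, and integrate over $\hat x_i$.\qed

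\medskip
We next show that the circles in the definition of $I$ can be replaced by much larger sets. Let $Z\subset Y$. A function $\rho=\sum_{y\in Z}\nu_y$ is called a \emph{smearing of $Z$ of order $k$} if there are radii $R_y\in[s_y,\infty]$ with the following two properties.
\begin{enumerate}
\item[(a)] If $R_y<\infty$, then $\int\nu_y=1$ and $0\le\nu_y\le4R_y^{-2}\mathbf 1_{\{|x-y|\le R_y\}}$. If $R_y=\infty$, then $\nu_y=0$.
\item[(b)] For all $x\in\R^2$ and $t>0$, at most $k$ points $y\in Z$ satisfy both $|x-y|\le2t$ and $R_y\ge t$.
\end{enumerate}

\begin{lem}\label{lem2}
Let $\rho$ be a smearing of $Z\subset Y$ of order $k$. Then $\rho\le Ck\,d_Y^{-2}$, and every Lipschitz function $u$ with compact support satisfies
\begin{equation}\label{tr}
\Big|\sum_{y\in Z}\big[|u|^2\big]_{y,s_y}-\int_{\R^2}\rho|u|^2dx\Big|\le Ck\,\|\nabla u\|_2\,\|u/d_Y\|_2 .
\end{equation}
\end{lem}

\noindent\textbf{Proof.} Put $\tau_y(x)=\max\{|x-y|,s_y\}$. Then $d_Y(x)\le|x-y|+3s_y\le4\tau_y(x)$. If $|x-y|\le R_y$, then also $\tau_y(x)\le R_y$. By (b), at most $k$ such points $y$ have $t\le\tau_y(x)<2t$. Summing over $t=2^nd_Y(x)/4$, $n\ge0$, we obtain
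\begin{equation}\label{sum}
\sum_{y\in Z:\ |x-y|\le R_y}\tau_y(x)^{-p}\le Ck\,d_Y(x)^{-p},\qquad p=1,2 .
\end{equation}
The case $p=2$ gives the bound on $\rho$.

Let $F=|u|^2$ and suppose that $R_y<\infty$. Denote by $F_y$ the mean of $F$ over $B(y,R_y)$. Then
\[
F_y-[F]_{y,s_y}=\int_0^{R_y}\Big(\mathbf 1_{\{r>s_y\}}-\frac{r^2}{R_y^2}\Big)\frac{d}{dr}[F]_{y,r}\,dr,
\]
and the factor in parentheses is at most $r/\max\{r,s_y\}$ in absolute value. Moreover, (a) and the $L^1$ Poincar\'e inequality give $|\int\nu_yF-F_y|\le CR_y^{-1}\int_{B(y,R_y)}|\nabla F|$. Hence
\[
\Big|[F]_{y,s_y}-\int\nu_yF\,dx\Big|\le C\int_{B(y,R_y)}\frac{|\nabla F|}{\tau_y}dx .
\]
This also holds for $R_y=\infty$, as one sees by integrating $\frac d{dr}[F]_{y,r}$ from $s_y$ to $\infty$. Summing over $y$ and using (\ref{sum}) with $p=1$, we get (\ref{tr}).\qed

\medskip
Let $S$ be a set of indices with $i\notin S$, and write $X_S=\{x_j:j\in S\}$. Let $\rho$ be a smearing of $X_S\subset Y_i$ of order $k$, depending measurably on $\hat x_i$. By Lemmas \ref{lem1} and \ref{lem2} and the Cauchy--Schwarz inequality,
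\begin{align}
\Big|\int\rho(x_i)|u_i|^2dX-\sum_{j\in S}I_{ij}\Big|&\le Ck\sqrt{D_iT_i},\label{tr1}\\
0\le\int\rho(x_i)\big(|\psi|^2-|u_i|^2\big)dX&\le Ck\delta(D_i+T_i).\label{tr2}
\end{align}

Two smearings will be used. For $\lambda\ge1$, the first one is
\[
\omega_{Y,\lambda}(x)=\sum_{y\in Y}\frac{\mathbf 1_{\{|x-y|\le\lambda d_Y(y)\}}}{\pi\lambda^2d_Y(y)^2}.
\]
It has order $C\lambda^2$, since the points with $\lambda d_Y(y)\ge t$ are at mutual distance at least $t/\lambda$.

The second one is a histogram. By a \emph{cell} we mean a half-open dyadic square or one of the four half-open quadrants. For a quadrant $P$ we set $1/|P|=0$. Given a finite set $Z$, write $n_P=\#(Z\cap P)$. For an integer $k\ge1$, let $\mathcal P_k(Z)$ be the partition of $\R^2$ into the maximal cells with $n_P\le k$, and define
\[
\rho_Z^k=\sum_{P\in\mathcal P_k(Z)}\frac{n_P}{|P|}\mathbf 1_P,\qquad W_k(Z)=\int_{\R^2}(\rho_Z^k)^2dx=\sum_{P\in\mathcal P_k(Z)}\frac{n_P^2}{|P|}.
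\]
The function $\rho^k_Z$ is bounded and has compact support. For $Z=X_S$ we write $\rho_S^k$ and $W_k(S)$.

\begin{lem}\label{lem3}
For any $Y\supset Z$, the function $\rho_Z^k$ is a smearing of $Z$ of order $Ck$. Moreover, $W_{k+1}(Z)\le W_k(Z)$, and for $k\ge2$,
\begin{equation}\label{hist}
\sum_{P\in\mathcal P_k(Z)}\frac{n_P}{|P|}\le\frac5kW_k(Z),\qquad\sum_{y\in Z}\rho^{k-1}_{Z\setminus\{y\}}(y)\ge\Big(1-\frac5k\Big)W_k(Z).
\end{equation}
\end{lem}

\noindent\textbf{Proof.} For $y\in Z\cap P$ with $P\in\mathcal P_k(Z)$, take $\nu_y=\mathbf 1_P/|P|$ and $R_y=2|P|^{1/2}$. If $P$ is bounded, its parent contains another point of $Z$, so that $s_y\le|P|^{1/2}$. Property (a) is clear. Property (b) holds because a disc of radius $2t$ meets at most $C$ disjoint cells of side at least $t/2$. Since $\mathcal P_k(Z)$ refines $\mathcal P_{k+1}(Z)$, Jensen's inequality gives $W_{k+1}\le W_k$.

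Call a dyadic square heavy if it contains more than $k$ points of $Z$. Every bounded cell of $\mathcal P_k(Z)$ is one of the four children of a heavy square, and every heavy square contains a minimal heavy square. The children of a minimal heavy square $P'$ belong to $\mathcal P_k(Z)$, and together they contribute at least $k^2/|P'|$ to $W_k(Z)$. Therefore
\[
\sum_{P\in\mathcal P_k(Z)}\frac1{|P|}\le16\sum_{P'\text{ heavy}}\frac1{|P'|}\le\frac{64}3\sum_{P'\text{ minimal heavy}}\frac1{|P'|}\le\frac{25}{k^2}W_k(Z).
\]
The Cauchy--Schwarz inequality now gives the first estimate in (\ref{hist}).

For $y\in Z$, the cell of $\mathcal P_k(Z)$ containing $y$ is also the cell of $\mathcal P_{k-1}(Z\setminus\{y\})$ containing $y$. Hence the second sum in (\ref{hist}) equals $\sum_{P\in\mathcal P_k(Z)}n_P(n_P-1)/|P|$, and the second estimate follows from the first.\qed

\medskip
The negative part of a Schr\"odinger operator is nonlocal. The next lemma bounds it by a multiplication operator.

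\begin{lem}\label{lem4}
Let $V$ be bounded with compact support, and suppose that $0\le V\le b\,d_Y^{-2}$. Then, as operators on $L^2(\R^2)$,
\[
A:=(-\Delta-V)_-\le(1+b)\,d_Y^{-2}.
\]
\end{lem}

\noindent\textbf{Proof.} Write $d=d_Y$. The range $\mathcal V$ of $A$ is finite dimensional and is spanned by exponentially decaying eigenfunctions. For $g\in\mathcal V$, integration by parts gives
\[
-{\rm Re}\,(d^2g,Ag)=\int_{\R^2}\Big(|\nabla(dg)|^2-\big(|\nabla d|^2+Vd^2\big)|g|^2\Big)dx\ge-(1+b)\|g\|_2^2 .
\]
Let $R$ be the compression of $d^2$ to $\mathcal V$. We have shown that $RA+AR\le2(1+b)$ on $\mathcal V$. Since $A$ is positive definite on $\mathcal V$, it follows that
\[
R=\int_0^\infty e^{-tA}(RA+AR)e^{-tA}dt\le(1+b)A^{-1}\quad\text{on }\mathcal V .
\]
Thus $\|dA^{1/2}\|^2\le1+b$. Taking adjoints, we get $\|A^{1/2}v\|_2^2\le(1+b)\|v/d\|_2^2$ for all $v\in L^2$.\qed

\medskip
We can now use the antisymmetry of $\psi$.

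\begin{lem}\label{lem5}
Let $S$ and $J$ be disjoint sets of indices, and suppose that $J$ meets at most $q'$ species. Then for $\theta>0$, $0<\eta<1$ and $k\ge1$,
\[
\theta\sum_{i\in J}\int\rho_S^k(x_i)|u_i|^2dX\le T+(1+\eta)q'\big\langle\Tr(-\Delta-\theta\rho_S^k)_-\big\rangle+\frac C\eta(1+k\theta)\delta^2(D+T).
\]
\end{lem}

\noindent\textbf{Proof.} The operator $A=(-\Delta-\theta\rho_S^k)_-$ depends only on $X_S$. Let $A_i$ denote $A$ acting in the variable $x_i$, $i\in J$. Since $\theta\rho_S^k\le-\Delta+A$, we have
\[
\theta\int\rho_S^k(x_i)|u_i|^2dX\le T_i+(u_i,A_iu_i)\le T_i+(1+\eta)(\psi,A_i\psi)+\frac2\eta\big(\psi-u_i,A_i(\psi-u_i)\big).
\]
Lemmas \ref{lem2}--\ref{lem4} with $Y=Y_i$ give $A_i\le C(1+k\theta)d_i^{-2}$. So the last term is controlled by Lemma \ref{lem1}. For fixed $X_S$, the function $\psi$ is antisymmetric in those variables of $J$ which belong to a given species. The Pauli principle therefore yields $\sum_{i\in J}(\psi,A_i\psi)\le q'\langle\Tr A\rangle$.\qed

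\medskip
\noindent\textbf{Proof of Proposition \ref{prop1}.} \textbf{(i):} Fix $\hat x_i$. We use the pointwise identity
\begin{equation}\label{id}
|\nabla(gv)|^2=g^2|\nabla v|^2+\nabla g\cdot\nabla(g|v|^2)
\end{equation}
with $g=w_i$ and $v=u_i$. The function $w_i$ is harmonic in each annulus $r<|x_i-x_j|<r_{ij}$, $j\sim i$. In Green's formula for this annulus, the term on the inner circle cancels the counterterm in (\ref{hi}). Hence
\begin{equation}\label{gs}
h_i(\psi)=\int_{\R^2}w_i^2|\nabla_iu_i|^2dx_i-\sum_{j\sim i}\frac{2\pi}{\log(a_{ij}/r_{ij})}\big[|u_i|^2\big]_{x_j,r_{ij}} .
\end{equation}
Here $w_i\ge1$, and the coefficients in the sum are at most $2\pi\delta$. After integration over $\hat x_i$, the terms with $s_{ij}\le\ell$ contribute at most $2\pi\delta I_i$ to the sum. If $s_{ij}>\ell$, we use the trace inequality
\[
\big[|u_i|^2\big]_{x_j,\ell}\le C\int_{B(x_j,\ell)}\big(|\nabla_iu_i|^2+\ell^{-2}|u_i|^2\big)dx_i .
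\]
These discs are disjoint, so
\[
\int h_i(\psi)\,d\hat x_i\ge(1-C\delta)T_i-2\pi\delta I_i-C\ell^{-2}\langle\chi_i\rangle ,
\]
where $\chi_i$ is the indicator of the event that $|x_i-x_j|<\ell<s_{ij}$ for some $j\sim i$. On this event, all other particles are at distance more than $2\ell$ from both $x_i$ and $x_j$. Such pairs $\{i,j\}$ are therefore disjoint. Each of them contains a particle outside a fixed largest species. Thus $\sum_i\chi_i\le2M$, and (i) follows.

\textbf{(ii):} Put $\mathcal R=\sqrt{DT}+\delta(D+T)$. Given $j$, let $i$ be a nearest neighbour of $j$. Then $d_{Y_i}(x_j)=d_j$ and $|x_i-x_j|\le d_j$, so the term $y=x_j$ of $\omega_{Y_i,1}(x_i)$ equals $1/(\pi d_j^2)$. Hence $\sum_jd_j^{-2}\le\pi\sum_i\omega_{Y_i,1}(x_i)$. By (\ref{tr1}) and (\ref{tr2}),
\[
D\le\sum_j\langle d_j^{-2}\rangle\le\pi I+C\mathcal R .
\]
For small $\delta$ the last term is at most $\frac12D+CT$, which proves (ii).

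\textbf{(iii):} Let $0<\eta\le\frac1{10}$ and $k=\lceil5/\eta\rceil$. Choose $S$ at random, including each index independently with probability $\eta$, and let $\E$ denote the average over $S$. It follows from (\ref{tr1}) that
\[
\E\sum_{i\notin S}\int\rho_S^k(x_i)|u_i|^2dX\ge\eta(1-\eta)I-Ck\mathcal R .
\]
On the other hand, (\ref{hist}), (\ref{tr1}) and (\ref{tr2}) give
\[
(1-\eta)\,\E\langle W_k(S)\rangle\le\E\sum_{i\in S}\big\langle\rho^{k-1}_{S\setminus\{i\}}(x_i)\big\rangle\le\eta^2I+Ck\mathcal R .
\]
Apply Lemma \ref{lem5} with $J$ the complement of $S$, $q'=q$ and $\theta=2K/(q\eta)$. By (\ref{LT}),
\[
q\Tr(-\Delta-\theta\rho_S^k)_-\le\frac{K}{q\eta^2}W_k(S).
\]
Averaging over $S$ and multiplying by $q/K$, we obtain
\[
\Big(2(1-\eta)-\frac{1+\eta}{1-\eta}\Big)I\le\frac qKT+C_\eta\Big(\sqrt{DT}+(\delta+q\delta^2)(D+T)\Big).
\]
The coefficient of $I$ is at least $1-5\eta$. If $q\delta^2$ is small enough in terms of $\eta$, then (ii) and Young's inequality bound the last term by $\eta I+C_\eta T$. Thus $(1-6\eta)I\le(q/K+C_\eta)T$. Taking $\eta$ small gives (iii).\qed

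\medskip
Stability now follows by choosing $\delta$ small compared with the quotient $T/I$.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}.} Take $\delta=c_0/(q\kappa)$, where $c_0>0$ is a small absolute constant. Then $q\delta^2\le c_0^2$. Parts (ii) and (iii) of Proposition \ref{prop1}, with $\eps=1$, give
\begin{equation}\label{rough}
I+D+\sum_i\langle d_i^{-2}\rangle\le CqT .
\end{equation}
By part (i), after decreasing $c_0$ if necessary,
\[
\mathcal E(\psi)+\frac{CM}{m_-a^2}e^{2q\kappa/c_0}\ge\frac{T-C\kappa\delta(T+I)}{2m_+}\ge\frac{T}{4m_+}\ge\frac{c}{q\,m_+}\sum_i\langle d_i^{-2}\rangle .
\]
This proves (\ref{main}) on $\mathcal M$. It extends to the form domain of $H$ by Lemma \ref{lemA} and Fatou's lemma.\qed

\section{Further Estimates for a Light Impurity}

In this section $q=2$, particle $1$ is the impurity, and particles $2,\dots,N$ are identical fermions. We keep the notation of Section 2. Note that (\ref{rough}) holds for all sufficiently small $\delta$. We need a version of Proposition \ref{prop1}(iii) which treats the two components separately.

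\begin{prop}\label{prop2}
For every $\eps>0$ there is $C_\eps$ such that, if $\delta\le1/C_\eps$, then
\[
I_1\le(1+\eps)\sqrt{\frac{T\,T_1}{\pi a^*}}+C_\eps T_1 .
\]
\end{prop}

\noindent\textbf{Proof.} Fix $0<\eta\le\frac1{10}$. Let $S$ be a random subset of $\{2,\dots,N\}$ which contains each index independently with probability $\eta$. Put $\overline W_k=\E\langle W_k(S)\rangle$. We divide the proof into three steps.

\medskip
\noindent{\em Step 1: The density of the fermions.} We claim that, for $\delta$ small in terms of $\eta$, there is $k\le C_\eta$ such that
\begin{equation}\label{TF}
\overline W_k\le(1+C\eta)\frac{\eta^2}{2\pi}T .
\end{equation}
By Lemmas \ref{lem2} and \ref{lem3}, $W_{10}(S)\le C\sum_id_i^{-2}$. Hence $\overline W_{10}\le CT$ by (\ref{rough}). The sequence $\overline W_k$ is nonnegative and nonincreasing. So for any integer $k_0\ge10$ there is $k\in[k_0,2k_0]$ with $\overline W_k-\overline W_{k+1}\le CT/k_0$.

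Let $J=\{2,\dots,N\}\setminus S$. The event $i\in S$ is independent of $S\setminus\{i\}$. Together with (\ref{hist}), this gives
\begin{equation}\label{mecke}
\E\sum_{i\in J}\langle\rho_S^k(x_i)\rangle=\frac{1-\eta}\eta\,\E\sum_{i\in S}\big\langle\rho^k_{S\setminus\{i\}}(x_i)\big\rangle\ge\frac{1-\eta}{\eta}\Big(\overline W_k-\frac{CT}{k_0}\Big).
\end{equation}

The Neumann Laplacian $-\Delta_P$ on a square $P$ has at most $\frac{|P|t}{4\pi}+\frac2\pi\sqrt{|P|t}+1$ eigenvalues below $t$. Integrating in $t$, we find for a constant $V\ge0$ that
\[
\Tr(-\Delta_P-V)_-\le(1+\eta)\frac{|P|V^2}{8\pi}+\frac C\eta V .
\]
Take $\theta=4\pi/\eta$. Neumann bracketing on the occupied bounded cells and the first estimate in (\ref{hist}) yield
\[
\Tr(-\Delta-\theta\rho_S^k)_-\le\Big((1+\eta)\frac{2\pi}{\eta^2}+\frac{C_\eta}{k_0}\Big)W_k(S).
\]
We insert this bound into Lemma \ref{lem5}, with $q'=1$, and average over $S$. Using (\ref{mecke}), (\ref{tr2}) and (\ref{rough}), we get
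\[
\frac{2\pi}{\eta^2}\Big(2(1-\eta)-(1+\eta)^2\Big)\overline W_k\le T+C_\eta\big(k_0^{-1}+k_0\delta\big)T .
\]
Choosing first $k_0$ large and then $\delta$ small proves (\ref{TF}).

\medskip
\noindent{\em Step 2: An estimate of $D_1$.} We claim that, for every $\lambda\ge3$,
\begin{equation}\label{D1}
D_1\le C\lambda^{-1/2}T+C_\lambda(I_1+T_1).
\end{equation}
Given a configuration, let $j$ be the fermion nearest to $x_1$, and let $i\ne j$ be the fermion nearest to $x_j$. Put $t=|x_i-x_j|=d_{Y_1}(x_j)$ and $t'=d_{Y_i}(x_j)=3s_{ij}$. Then
\[
t\le2d_1,\qquad t'\le|x_1-x_j|\le d_1,\qquad d_j\le\max\{t,t'\}.
\]
We split the integral defining $D_1$ into three parts.

\textbf{Case 1:} $d_1\le\lambda^2t$. Then $|x_1-x_j|\le\lambda^2t$, and so $d_1^{-2}\le4t^{-2}\le4\pi\lambda^4\omega_{Y_1,\lambda^2}(x_1)$. By (\ref{tr1}), this part is at most $C_\lambda(I_1+\sqrt{D_1T_1})$.

\textbf{Case 2:} $d_1>\lambda^2t$ and $d_1\ge\lambda t'$. Then $d_1^{-2}\le\lambda^{-2}d_j^{-2}$. By (\ref{rough}), this part is at most $C\lambda^{-2}T$.

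\textbf{Case 3:} $\lambda^2t<d_1<\lambda t'$. Then $|x_i-x_j|<3s_{ij}/\lambda$ and $d_1^{-2}\le s_{ij}^{-2}$. Since $|u_1|\le|\psi|=w_i|u_i|$, this part is at most
\[
\sum_{i\ne j}\int s_{ij}^{-2}\int_{B(x_j,3s_{ij}/\lambda)}w_i^2|u_i|^2\,dx_i\,d\hat x_i .
\]
By (\ref{w}), the $L^2$ norm of $w_i^2$ on this disc is at most $C\lambda^{-1/2}s_{ij}$. So H\"older's inequality, (\ref{sob}) and (\ref{rough}) bound the sum by $C\lambda^{-1/2}T$.

Adding the three parts and using Young's inequality, we obtain (\ref{D1}).

\medskip
\noindent{\em Step 3: Conclusion.} Let $k$ be as in Step 1. For fixed $\hat x_1$, H\"older's inequality and (\ref{GN}) give
\[
\int_{\R^2}\rho_S^k|u_1|^2dx_1\le\Big(\frac2{a^*}W_k(S)\int_{\R^2}|\psi|^2dx_1\Big)^{1/2}\Big(\int_{\R^2}|\nabla_1u_1|^2dx_1\Big)^{1/2}.
\]
Integrate over $\hat x_1$ and average over $S$. Since $\E\sum_{j\in S}I_{1j}=\eta I_1$, it follows from (\ref{tr1}) and (\ref{TF}) that
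\[
I_1\le\frac1\eta\Big(\frac{2\overline W_kT_1}{a^*}\Big)^{1/2}+C_\eta\sqrt{D_1T_1}\le(1+C\eta)\sqrt{\frac{T\,T_1}{\pi a^*}}+C_\eta\sqrt{D_1T_1}.
\]
Use (\ref{D1}) with $\lambda$ large in terms of $\eta$. The last term is then at most $\eta\sqrt{TT_1}+\eta I_1+C_\eta T_1$. Taking $\eta$ small finishes the proof.\qed

\section{Optimal Estimates}

We now turn to upper bounds. The next proposition shows that the energy is exponentially large as soon as $2\pi\delta$ exceeds the quotient in (\ref{O}) for some family of orbitals, with only a polynomial loss.

\begin{prop}\label{prop3}
Let $a_{ij}=1$ and $m_i\ge\frac12$ for all $i\sim j$. For each species let $\{v_{\sigma n}\}_{n=1}^{N_\sigma}$ be orthonormal Lipschitz functions, and put $\varrho_\sigma=\sum_n|v_{\sigma n}|^2$. Suppose that $\Lambda\ge N$, that all $v_{\sigma n}$ vanish outside one compact set of area at most $\Lambda$, and that $\sum_{\sigma,n}(|v_{\sigma n}|^2+|\nabla v_{\sigma n}|^2)\le\Lambda$ a.e. If $0<\delta\le1$ and
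\[
\mathcal F_\delta:=\sum_\sigma\frac1{2m_\sigma}\Big(\sum_n\|\nabla v_{\sigma n}\|_2^2-2\pi\delta\sum_{\tau\ne\sigma}\int_{\R^2}\varrho_\sigma\varrho_\tau\,dx\Big)\le-\frac1\Lambda,
\]
then $E\le-\Lambda^{-C}e^{2/\delta}$.
\end{prop}

\noindent\textbf{Proof.} Let $0<s<1$. We first work with the scattering length $a'=se^{1/\delta}$ in place of $1$. Let $\Psi$ be the product over $\sigma$ of the normalized Slater determinants of the $v_{\sigma n}$. Let $r^{(2)}$ be the second smallest of the distances $|x_i-x_j|$ with $i<j$, $i\sim j$. Define
\[
w(r)=1+\delta\log_+\frac sr,\qquad g=\prod_{i<j,\ i\sim j}w(|x_i-x_j|),\qquad\Theta=\min\Big\{1,\Big(\frac{r^{(2)}}s-1\Big)_+\Big\},
\]
and $\psi=g\Theta\Psi$. Since $w(r)=\delta\log(a'/r)$ for $r<s$, the function $\psi$ is admissible up to normalization. Where $\Theta\ne0$, at most one of the above distances is $\le s$. So (\ref{id}) and Green's formula give, as in (\ref{gs}),
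\begin{equation}\label{trial}
\mathcal E(\psi)=\sum_i\frac1{2m_i}\Big(\int g^2|\nabla_i(\Theta\Psi)|^2dX-2\pi\delta\sum_{j\sim i}\int\big[|\Theta\Psi|^2\big]_{x_j,s}\,d\hat x_i\Big).
\end{equation}

In each variable, $\Psi$ lies in the span of the orbitals of the corresponding species. By the Cauchy--Schwarz inequality, the marginal density of $|\Psi|^2$ in any $l$ variables is therefore at most $\Lambda^l$. The same holds for $|\nabla_i\Psi|^2$ if $x_i$ is among these variables. We use these bounds with $l\le4$, together with the following facts:
\begin{itemize}
\item $g^2\Theta^2\le1+\sum_{i<j}(w(|x_i-x_j|)^2-1)$, and $\int_{\R^2}(w(|x|)^2-1)dx\le Cs^2$;
\item $|\nabla_i\Theta|\le1/s$, and $\Theta=1$ unless two distinct pairs both have distance less than $2s$.
\end{itemize}
Since $3\le N\le\Lambda$, we obtain
\[
\|\psi\|_2^2\le1+\Lambda^Cs^2,\qquad\|g\Theta\nabla_i\Psi\|_2^2\le\|\nabla_i\Psi\|_2^2+\Lambda^Cs^2,\qquad\|g\Psi\nabla_i\Theta\|_2^2\le\Lambda^Cs^{-2}s^4 .
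\]
In the same way, dropping $\Theta$ from a circular mean in (\ref{trial}) changes its integral by at most $\Lambda^Cs^2$.

If $i$ and $j$ belong to species $\sigma\ne\tau$, the marginal of $|\Psi|^2$ in $(x_i,x_j)$ is $\varrho_\sigma(x_i)\varrho_\tau(x_j)/(N_\sigma N_\tau)$. Also $|\nabla\varrho_\sigma|\le\Lambda$. Consequently there is an absolute constant $p$ such that
\[
\mathcal E(\psi)\le\mathcal F_\delta+\Lambda^ps,\qquad\|\psi\|_2^2\le1+\Lambda^ps .
\]
Take $s=\Lambda^{-p-2}$. Then the ground state energy with scattering length $a'$ is at most $-1/(4\Lambda)$. The dilation $\psi\mapsto(a')^N\psi(a'\,\cdot)$ restores the scattering length $1$ and multiplies the energy by $(a')^2=s^2e^{2/\delta}$.\qed

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

In both proofs we fix $0<\eps<\frac12$, derive a lower and an upper bound, and finally let $\eps\to0$.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.} For the lower bound, define $\delta$ by $2\pi\delta(1+2\eps)q=K$. Then $q\delta^2\to0$ as $q\to\infty$. For large $q$, Proposition \ref{prop1}(iii) gives $(1-C\delta)T-2\pi\delta I\ge0$. Since $M\le N$, part (i) yields
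\[
e(q)\ge-C\exp\Big((1+2\eps)\frac{4\pi q}K\Big).
\]

For the upper bound, choose orthonormal $v_1,\dots,v_l\in C_0^\infty(\R^2)$ whose density $\varrho$ satisfies $\sum_n\|\nabla v_n\|_2^2\le(1+\eps)K\int\varrho^2$. Use these orbitals for every species, so that $N=lq$. Define $\delta$ by $2\pi\delta(q-1)=(1+2\eps)K$. Then $\mathcal F_\delta\le-\eps qK\int\varrho^2$. For large $q$, Proposition \ref{prop3} applies with $\Lambda=C_\eps q$ and gives
\[
e(q)\le-(C_\eps q)^{-C}\exp\Big(\frac{4\pi(q-1)}{(1+2\eps)K}\Big).
\]
The two bounds prove the theorem.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm3}.} For the lower bound, take $1/\delta=(1+2\eps)\sqrt{\pi\kappa/a^*}$. For large $\kappa$, Proposition \ref{prop1}(i), (\ref{rough}) and Proposition \ref{prop2} give
\begin{align*}
\mathcal E(\psi)+Ce^{2/\delta}&\ge(1-C\delta)\Big(T_1+\frac{T-T_1}\kappa\Big)-2\pi\delta I_1-\frac{2\pi\delta}\kappa I\\
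&\ge\Big(1-C_\eps\delta-\frac1\kappa\Big)\Big(T_1+\frac T\kappa\Big)-\frac{1+\eps}{1+2\eps}\cdot2\sqrt{\frac{T\,T_1}\kappa}\ \ge\ 0 .
\end{align*}
The constants do not depend on $N$. Hence
\[
e_{\rm pol}(\kappa)\ge-C\exp\Big((1+2\eps)\sqrt{4\pi\kappa/a^*}\Big).
\]

For the upper bound, choose a real $v\in C_0^\infty(\R^2)$ with $\|v\|_2=1$ and $\|\nabla v\|_2^2\le(1+\eps)\frac{a^*}2\|v\|_4^4$. This is the orbital of the impurity. Cover its support by finitely many disjoint squares $P$, so small that
\[
\sum_P\Big(\inf_Pv^2\Big)\int_Pv^2dx>(1-\eps)\|v\|_4^4 .
\]
Let $n=\sqrt{a^*\kappa/(4\pi)}$. In each square $P$, put one fermion into each of the lowest $\lfloor n\int_Pv^2\rfloor$ Dirichlet eigenfunctions. By Weyl's law, the sum of the lowest $l$ Dirichlet eigenvalues of $P$ is $(2\pi+o(1))l^2/|P|$ as $l\to\infty$. Moreover $(\int_Pv^2)^2\le|P|\int_Pv^4$. So for large $\kappa$,
\[
\mathcal F_\delta\le\|v\|_4^4\Big\{(1+\eps)\Big(\frac{a^*}2+\frac{2\pi n^2}\kappa\Big)-2\pi\delta(1-\eps)n\Big\}=a^*\|v\|_4^4\Big\{1+\eps-(1-\eps)\delta\sqrt{\frac{\pi\kappa}{a^*}}\Big\}.
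\]
Take $1/\delta=\frac{1-\eps}{1+2\eps}\sqrt{\pi\kappa/a^*}$, so that $\mathcal F_\delta\le-\eps a^*\|v\|_4^4$. The Dirichlet eigenfunctions are products of sines, and hence Proposition \ref{prop3} applies with $\Lambda=C_\eps\kappa$. It gives
\[
e_{\rm pol}(\kappa)\le-(C_\eps\kappa)^{-C}\exp\Big(\frac{1-\eps}{1+2\eps}\sqrt{4\pi\kappa/a^*}\Big),
\]
and the theorem follows.\qed

\appendix
\section{Appendix: The Quadratic Form}

Here we identify $\mathcal E$ with the quadratic form of $H$. For $i\sim j$, let $\Gamma_{ij}=\{x_i=x_j\}$, and let $\Omega$ be the complement of the union of these planes. For such a pair we use the coordinates $z=x_i-x_j$ and $\zeta\in\R^{2N-2}$, where $\zeta$ consists of the centre of mass of the pair and the other positions. For large $\lambda$ put
\[
G\xi=(H_0+\lambda)^{-1}\sum_{i<j,\ i\sim j}\xi_{ij}(\zeta)\,\delta_0(z),
\]
where $\delta_0$ is the Dirac mass. We use the following properties of $H$, considered first without symmetry constraints; see \cite{DFT,GH}.
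\begin{itemize}
\item $H$ is self-adjoint and bounded below, and it commutes with permutations within each species.
\item Its form domain consists of the functions $\varphi+G\xi$ for which
\[
\|\varphi\|_{H^1}^2+\sum_{i<j,\ i\sim j}\int\log(2+|p|^2)\,|\hat\xi_{ij}(p)|^2dp<\infty,
\]
and this expression is equivalent to the square of the form norm.
\item If $\varphi\in H^2$, $\xi_{ij}\in C_0^\infty$, and $\psi=\varphi+G\xi$ has an expansion of the form (\ref{BP}) at each plane, then $\psi\in D(H)$ and $H\psi=H_0\psi$ on $\Omega$.
\end{itemize}

\begin{lem}\label{lemA}
The span of $\mathcal M$ is a form core for $H$ on the antisymmetric subspace, and the form of $H$ equals $\mathcal E$ on it.
\end{lem}

\noindent\textbf{Proof.} Let $\mathcal C$ be the space of all $f\phi$ with $\phi$ Lipschitz and compactly supported. By (\ref{id}) with $g=f$ and Green's formula, the limit (\ref{hi}) exists and
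\[
h_i(f\phi)=\int_{\R^2}\big(f^2|\nabla_i\phi|^2-f(\Delta_if)|\phi|^2\big)dx_i ,
\]
where $\Delta_if$ is computed pointwise on $\Omega$. We have $f\Delta_if\in L^1_{\rm loc}(\R^{2N})$, and $f\in L^p_{\rm loc}(\R^{2N})$ for all $p<\infty$. Thus $\mathcal E$ is continuous on $\mathcal C$ with respect to the norm
\[
\|f\phi\|_*^2=\int\Big(f^2|\nabla\phi|^2+\Big(f^2+\sum_i|f\Delta_if|\Big)|\phi|^2\Big)dX .
\]

Let $\mathcal C_0\subset\mathcal C$ be spanned by $C_0^\infty(\Omega)$ and by the functions
\[
\psi_\xi=\xi(\zeta)\chi(z)\log(a_{ij}/|z|),
\]
where $\xi,\chi\in C_0^\infty$, $\chi=1$ near $0$, and the support meets no plane other than $\Gamma_{ij}$. The distribution $(H_0+\lambda)\psi_\xi$ is a nonzero multiple of $\xi(\zeta)\delta_0(z)$ plus an $L^2$ function. Hence $\psi_\xi$ differs from a nonzero multiple of $G\xi$ by an element of $H^2$. It follows that $\mathcal C_0\subset D(H)$. Green's formula gives $h_i(\psi)=-\int\bar\psi\Delta_i\psi\,dx_i$ for $\psi\in\mathcal C_0$, and so $\mathcal E(\psi)=(\psi,H\psi)$ there.

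The planes have codimension two, so $C_0^\infty(\Omega)$ is dense in $H^1(\R^{2N})$. For the same reason, the functions $\xi$ allowed above are dense in $H^1(\R^{2N-2})$, and hence in the logarithmic norm. Therefore $\mathcal C_0$ is a form core for $H$.

It remains to check that $\mathcal C_0$ is dense in $\mathcal C$ for $\|\cdot\|_*$. Two distinct planes intersect in codimension four. Cutting $\phi$ off within distance $r$ of these intersections changes it by $o(1)$ in this norm as $r\to0$, because H\"older's inequality bounds the term containing the gradient of the cutoff by $O(r^{-2}r^{3})$. After mollifying and using a partition of unity, we may assume that $\psi=b(\zeta,z)f_{ij}(|z|)$, where $b\in C_0^\infty$ and its support meets no other plane. Replace $b$ by $b\big(\zeta,(1-\chi(z/r))z\big)$. For small $r$ the resulting function lies in $\mathcal C_0$, and it tends to $\psi$ in $\|\cdot\|_*$ by dominated convergence.

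Since the form of $H$ is closed, $\mathcal C$ is a form core and the form equals $\mathcal E$ on it. Projecting onto the antisymmetric subspace completes the proof.\qed

\end{document}
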